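\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dn}{dn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}
\title[Harmonic 2-tori of energy at most $8\pi$]{Harmonic 2-tori of energy at most
$8\pi$: quadrature domains, classification and sharp energy estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
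Around 1990 harmonic maps from a torus $T$ to the round $2$-sphere became objects of
algebraic geometry. Pinkall and Sterling \cite{PS}, Hitchin \cite{Hi} and Bobenko
\cite{Bo} expressed the non-conformal ones by theta functions of a hyperelliptic curve,
whose genus $g$ is called the \emph{spectral genus}. This description does not tell
which maps exist on a given torus, since the curve has to satisfy transcendental period
conditions. The calculus of variations looks at the same maps through their energy
\[
E(N)=\tfrac12\int_T|dN|^2 .
\]
It singles out the level $8\pi$, at which maps of degree zero can first split off a pair
of bubbles. But it says little about the critical points below this level, the minima
being the constant maps.

Ferus, Leschke, Pedit and Pinkall \cite{FLPP} connected the two points of view. Their
quaternionic Pl\"ucker formula bounds $E$ from below by a quadratic function of $g$.
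They deduced that a harmonic torus with $E<4\pi$ is a homomorphism into a great circle,
and conjectured that the optimal constant is $2\pi^2$. The whole range below $8\pi$
later appeared in the work of Karpukhin, M\'etras and Polterovich \cite{KMP} on
extremal metrics for the Dirac operator, which relies on the bound $4\pi$.

In this paper we determine all harmonic tori with $E\le 8\pi$, in every conformal
class. By Theorem~\ref{thm:main} the non-constant ones are
\begin{enumerate}
\item the elliptic functions of degree two and their conjugates;
\item homomorphisms onto great circles;
\item an explicit two-parameter family of equivariant maps, which contains the Gauss
maps of the unduloids;
\item one further map, unique up to translations and rotations, on each torus whose
Green function has five critical points and whose reduced modulus $\tau$ has
$|\Re\tau|\ne\frac12$.
\end{enumerate}
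The maps in the last item have spectral genus two and no continuous symmetry. The
condition on the torus refers to the theorem of Lin and Wang \cite{LW1} that the Green
function has either three or five critical points. The classification comes with the
estimates
\[
E(N)>
\begin{cases}
2\pi^2&\text{if}\quad g\ge1,\\
4\pi^2/\sqrt3&\text{if}\quad g\ge2,\\
8\pi&\text{if}\quad g\ge3,
\end{cases}
\]
the first two of which are sharp. In particular, the conjecture of \cite{FLPP} is true.
The constant $2\pi^2$ can also be reached by inserting the recent proof of the Willmore
conjecture in $S^4$, due to Ni and Wang \cite{NW}, into the argument of \cite{FLPP}.
That route does not give the classification, and we make no use of it.

Our starting point is a picture of the spectral curve. The unit circle in the plane of
the spectral parameter cuts the curve into two halves. On one half $X$ the Floquet
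multipliers define a holomorphic map
\[
a\colon X\to J
\]
to the dual torus $J$ of $T$, and
\[
E(N)=8\pi\,\frac{\text{area of $a$}}{\text{area of $J$}}\,.
\]
The harmonic map closes up when the curve $a(\del X)$ runs through a point of order at
most two. Moreover, $X$ is a quadrature domain spread over $J$. The simplest such
domains are those filled by the Hele-Shaw flow from a point source in $J$. We will show
that the maps in item (4) belong to the moment at which this flow reaches the last half
period. The difficulty is that $a$ need not be injective. It is injective for the maps
in item (4), but this emerges only at the end of the proof.

In Section~\ref{sec:data} we combine the Pl\"ucker formula with a parity argument to
obtain $g\le2$. Section~\ref{sec:quad} treats $g\le 1$ and proves a compactness lemma.
In Section~\ref{sec:two} we deform curves of genus two so as to lower the energy. These
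are Whitham deformations, introduced into the subject by Grinevich and Schmidt
\cite{GS}, used for classification in \cite{HKS}, and studied in genus two in
\cite{KPS,CKKS}. They become singular when $a(\del X)$ has a cusp, as it does for the
Wente tori. The main step is to show that a cusp forces $E>8\pi$. It follows that all
our curves of genus two lie in one connected family, obtained by folding the edge of a
strip. In Section~\ref{sec:HS} we identify this family with Hele-Shaw domains. The
relation between Hele-Shaw and Whitham flows is due to Krichever, Mineev-Weinstein,
Wiegmann and Zabrodin \cite{KMWZ}. To control the topology of the domains we count
critical orbits of the Schwarz reflection, as Lee and Makarov \cite{LM} did in the
plane. Bergweiler and Eremenko \cite{BE} used a similar count for the Green function.
Section~\ref{sec:final} collects the results and adds an area estimate for tori of
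constant mean curvature.

\section{Spectral data of harmonic tori}\label{sec:data}
We recall what we need of the integrable systems theory, and then bound the spectral
genus.

\subsection{Preliminaries}
Let $N\colon T=\C/\Gamma\to S^2$ be harmonic and not conformal. Its Hopf differential is
a non-zero constant multiple of $dz^2$. After scaling $z$ by a positive factor, $N$
determines a real function $u$ on $T$ with
\begin{equation}\label{eq:sinh}
u_{z\bar z}+2\sinh 2u=0
\end{equation}
and a point $\lambda_0\in S^1$. Equation \eqref{eq:sinh} is the compatibility condition,
for all $\lambda\in\C^*$, of
\begin{align}
\delbar\psi_1&=e^u\psi_2, & \del\psi_2&=-e^u\psi_1,\label{eq:Dirac}\\
\del\psi_1&=u_z\psi_1+\lambda^{-1}e^{-u}\psi_2, &
\delbar\psi_2&=u_{\bar z}\psi_2-\lambda e^{-u}\psi_1.\label{eq:Lax}
\end{align}
The holonomy of this system has determinant one and is unitary for $|\lambda|=1$. At
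$\lambda_0$ it is $\pm1$, and $N=[\psi_1:\bar\psi_2]$ for a solution $\psi$. Conversely,
$u$ and such a $\lambda_0$ give a harmonic map of $T$, unique up to rotations. We put
\[
t=\frac1\pi\int_Te^{2u}=\frac1\pi\int_T\cosh 2u,\qquad\text{so that}\qquad E(N)=8\pi t .
\]
In the language of \cite{FLPP}, the solutions of \eqref{eq:Dirac} are the holomorphic
sections of a quaternionic line bundle of Willmore energy $4\pi t$. The quaternionic
structure is $\psi j=(-\bar\psi_2,\bar\psi_1)$, and it replaces $\lambda$ by
$1/\bar\lambda$ in \eqref{eq:Lax}.

The unitary multipliers $\gamma\mapsto e^{i(k\bar\gamma+\bar k\gamma)}$ of $\Gamma$ are
parametrized by the points $k$ of the dual torus $J=\C/\Lambda$, where
$\Lambda=i\pi|T|^{-1}\Gamma$ and $|T|$ denotes area. Thus $J$ is similar to $T$, and
$|J|=\pi^2/|T|$. Multipliers with values $\pm1$ correspond to the subgroup $J_2$
consisting of $0$ and the three \emph{half periods}.

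\subsection{Zeros of holomorphic sections}
For $c\in J_2$ let $h(c)$ be the quaternionic dimension of the space of solutions of
\eqref{eq:Dirac} with multiplier $c$. At a zero of order $n$ a solution has leading term
$(c_1z^n,c_2\bar z^n)\neq0$, see \cite[Section 3]{FLPP}. The next lemma is the simplest
case of the Pl\"ucker formula.

\begin{lemma}\label{lem:Pluecker}
A non-trivial solution of \eqref{eq:Dirac} with multiplier in $J_2$ has fewer than $t$
zeros, counted with multiplicity.
\end{lemma}
\begin{proof}
The function $\phi=\psi_1/\bar\psi_2$ is periodic, and away from the zeros of $\psi$
\[
\frac{|\phi_{\bar z}|}{1+|\phi|^2}=e^u,\qquad
\del\delbar\log|\psi|^2=\frac{|\phi_z|^2}{(1+|\phi|^2)^2}-e^{2u}.
\]
Integration shows that there are at most $t$ zeros. In the case of equality $\phi$ is
antiholomorphic of finite energy, and so extends to $T$. By the first formula it is an
unbranched covering of the sphere, which is impossible.
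\end{proof}

\begin{lemma}\label{lem:parity}
If $t\le1$, then $h(c)\le1$ for all $c\in J_2$. If in addition $u(-z)=u(z)$ and
$h(0)=1$, then $h(c)=0$ for $c\ne0$.
\end{lemma}
\begin{proof}
If $h(c)\ge2$, some solution has a zero, against Lemma~\ref{lem:Pluecker}. Now let $u$
be even and $h(0)=h(c)=1$ with $c\ne0$. Pass to the double cover $\hat T$ on which $c$
is trivial. There the periodic solutions have complex dimension at least four, and each
has at most one zero, which is simple, since $2t\le2$. The involution
$\psi\mapsto(\psi_1(-z),-\psi_2(-z))$ anticommutes with $j$. Hence there is a complex
$2$-plane of solutions with $\psi_1$ even and $\psi_2$ odd. Let $f\colon\hat T\to\C$ be
the determinant of a basis of this plane.

If $f(z)=0$, a solution in the plane vanishes at $z$ and $-z$, so $z=-z$. Conversely, at
each of the four fixed points $z_0$ all second components vanish, so that one solution
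in the plane has a zero. By parity its leading term is $(0,c_2(\bar z-\bar z_0))$. An
independent solution cannot vanish at $z_0$, since a combination would then have a
double zero. So $f$ has exactly four zeros, each of index $-1$. But the indices of a
complex function on a closed surface add up to zero.
\end{proof}

\subsection{The spectral curve}
Let $\D$ be the unit disk. For $\alpha_1,\dots,\alpha_g\in\D\setminus\{0\}$ put
\[
A(\lambda)=\prod_j(\lambda-\alpha_j)(1-\bar\alpha_j\lambda).
\]
Assume for the moment that the $\alpha_j$ are distinct. Let $\Sigma$ be the curve
$\eta^2=\lambda A$, let $X$ be its part over $\D$, and let $p$ and $q_j$ be the points
over $0$ and $\alpha_j$. The words even and odd refer to the hyperelliptic involution.
A \emph{Floquet pair} consists of differentials
\[
da=\frac{B\,d\lambda}{\eta},\qquad db=-\frac{B^*d\lambda}{\lambda\eta},\qquad
B^*(\lambda)=\lambda^g\,\overline{B(1/\bar\lambda)},
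\]
where $B\ne0$ is a polynomial of degree at most $g$, such that
\[
d\bar a-db=dw
\]
for an odd function $w$ on $\bar X\setminus\{p\}$ which vanishes on $\del X$. Then $w$ is
harmonic, and its principal part at $p$ is a non-zero multiple of $\lambda^{-1/2}$.
Conversely, the Dirichlet problem provides such a $w$, and by reflection $dw$ has the
above form. So Floquet pairs exist, and $B$ is unique up to a constant factor. With odd
primitives near $p$ we put $m=\lim_p ab$. Stokes' Theorem for $w\,da$ gives
\begin{equation}\label{eq:area}
\tfrac i2\int_Xda\wedge d\bar a=\pi m .
\end{equation}
In particular $m>0$.

\begin{definition}
A \emph{spectral datum} is a Floquet pair together with a lattice $\Lambda$ containing
the periods of $da$ on $X$. It defines an odd map $a\colon\bar X\to J=\C/\Lambda$ with
$a(p)=0$, and the number $t=\pi m/|J|$. A \emph{closing point} is a point of $S^1$ over
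which $a$ takes a value in $J_2$. These values and the values $a(q_j)\in J_2$ are the
\emph{marks} of the datum.
\end{definition}

We use the following known facts \cite{PS,Hi,Bo}; see also \cite{HKS}.
\begin{enumerate}
\item[(S1)] For every solution $u$ of \eqref{eq:sinh} on $T$, the system
\eqref{eq:Dirac}, \eqref{eq:Lax} has a parallel trace free endomorphism $\xi(\lambda)$,
the minimal polynomial Killing field. It has no zeros on $\C^*$, and $\det\xi$ is a
monomial times a polynomial $A$ as above, possibly with multiple roots. Each holonomy has
the form $f_1+f_2\xi$ with $f_1,f_2$ holomorphic on $\C^*$. We call $g$ the spectral
genus. One has $g=0$ if and only if $u=0$, and $g\le1$ if and only if $u$ is constant in
some direction.
\item[(S2)] If the $\alpha_j$ are distinct, the Floquet pair with
$b=\lambda^{-1/2}+O(\lambda^{1/2})$ and the dual lattice of $\Gamma$ form a spectral
datum. The holonomy along $\gamma$ has eigenvalues $e^{\pm i(a\bar\gamma+b\gamma)}$,
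where $b=\bar a-w$, and $m$ is the mean value of $e^{2u}$.
\item[(S3)] Every spectral datum, scaled as in (S2), comes from a solution $u$ on the
corresponding torus, and $u$ can be chosen even. For $g\le2$ the datum determines $u$ up
to translation.
\end{enumerate}
The even solution is the one with zero phase vector in the theta function formula of
\cite{Bo}. By (S2) our two definitions of $t$ agree, and the closing points are the
points of $S^1$ with holonomy $\pm1$. Our $g$ is the arithmetic genus. It is at least the
genus used in \cite{FLPP}, and the two agree in the range of the next theorem.

\begin{theorem}\label{thm:marks}
Let $u$ be a solution with $t\le1$. Then the $\alpha_j$ are distinct, and so are the
marks. If there are at least two marks, all of them are half periods. In particular,
$g\le3$, and $g\le2$ if there is a closing point.
\end{theorem}
\begin{proof}
Let $\alpha$ be a root of $A$ of multiplicity $n$, and let $v$ be a column of $\xi$ at
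the base point with $v(\alpha)\ne0$. From $\xi^2=-\det\xi$ and $f_1^2+f_2^2\det\xi=1$ we
get $\xi v\equiv0$ and $f_1\equiv\pm1$ modulo $(\lambda-\alpha)^n$. Let $\psi(\lambda)$
be the solution with initial value $v(\lambda)$. Then $\psi$ and its first $n-1$
derivatives at $\lambda=\alpha$ solve \eqref{eq:Dirac} with a common multiplier in $J_2$.
Applying $j$ gives $n$ such solutions at $1/\bar\alpha$. A closing point gives two.

All these solutions are independent over $\C$. Indeed, a solution of \eqref{eq:Dirac} is
determined by its second component. So their span carries the operator sending $\psi$ to
the solution with second component $e^u(\del-u_z)\psi_1$. By \eqref{eq:Lax} it multiplies
$\psi(\lambda)$ by $\lambda^{-1}$, and our solutions form Jordan chains for it.

Now $h(c)\le1$ shows that the roots are simple and the marks distinct. The remaining
claim is the second part of Lemma~\ref{lem:parity}, applied to an even solution with the
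same datum.
\end{proof}

\section{Spectral curves as quadrature domains}\label{sec:quad}
From now on we work with the map $a$. The real form $\frac12\Re(w\,da)$ is closed and
even, and it has no period around $p$. It is therefore the differential of an even
function $U$, which we normalize to vanish on $\del X$. In the metric $|da|^2$ we have
\begin{equation}\label{eq:U}
\Delta U=1-\pi m\,\delta_p\quad\text{on }X,\qquad U=0,\quad dU=0\quad\text{on }\del X .
\end{equation}
This says that $X$ is a quadrature domain for a point mass.

\subsection{Spectral genus zero and one}
For $g=0$ the primitive $a$ maps $X$ onto the disk of radius $\sqrt m$. For $g=1$ we have
$X=\{|\Im v|<\pi/4\}/L\Z$ with $L>0$ and $p=0$. Up to a factor,
\[
a=\tfrac12\sum_{n\in\Z}\tanh(v-nL),\qquad b=\tfrac12\sum_{n\in\Z}\coth(v-nL),
\]
summed symmetrically, because $b=\bar a$ on the boundary. The period of $da$ is $1$. On
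the upper boundary $v=s+i\pi/4$ we have $a=x+iy$, where
\begin{equation}\label{eq:genus1}
\begin{gathered}
x(s)=\tfrac12\sum\tanh2(s-nL),\qquad y(s)=\tfrac12\sum\sech2(s-nL),\\
m=\tfrac14\sum\sech^2nL .
\end{gathered}
\end{equation}
Since $x'>0$, this curve is a periodic graph. Comparing periods and poles we see that
$y/y(0)$ is a Jacobi function $\dn$ with real period $L$ in $s$, and that $4y^2-x'$ is
constant. The constant is positive by \eqref{eq:genus1}. The height $y$ is an even
function of $x$, strictly decreasing on $[0,\frac12]$.

\begin{lemma}\label{lem:heights}
We have $y<2m$ everywhere, $2y<\pi m$ at the points of zero curvature, and
$\sqrt3/4\le y<\sqrt3\,m$ where $x=\frac14$.
\end{lemma}
\begin{proof}
The first claim follows from $\sech2nL<\sech^2nL$ for $n\ne0$.

For the second let $\nu=\min\dn$ and $Y=\dn^2$. Then $x'$ is proportional to $Y-\gamma$
with $0<\gamma<\nu^2$, and the squared slope is proportional to
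$(1-Y)(Y-\nu^2)/(Y-\gamma)^2$. The curvature does not vanish at the extrema of $y$.
Elsewhere it vanishes only if $Y-\gamma$ is the harmonic mean of $1-\gamma$ and
$\nu^2-\gamma$. Then
\[
Y-\gamma\le\sqrt{(1-\gamma)(\nu^2-\gamma)}\le\nu-\gamma,
\]
that is, $\dn\le\sqrt\nu$. Values of $\dn$ half a period apart have product $\nu$, so the
mean of $\dn$ exceeds $\sqrt\nu$. Finally, $x'$ increases with $y$. Hence the mean of $y$
with respect to $s$ is at most $\int_0^1y\,dx=\pi m/2$.

For the third, $x(s)=\frac14$ implies $0<\tanh2s\le\frac12$. So $\cosh2s\le2/\sqrt3$ and
$y\ge\sqrt3/4$. Let $L\ge1$. The terms $\pm n$ of $a$ add up to
$i\cosh2s/(\cosh2nL+i\sinh2s)$. Since $\cosh2nL>3.7$, this has modulus less than
$\frac34\sech^2nL$. Therefore
\[
\tfrac18+\tfrac{\sqrt3}2y\le|a|<\tfrac12+\tfrac34\sum_{n\ge1}\sech^2nL
=\tfrac18+\tfrac32m .
\]
For $L\le1$ Poisson summation gives $m\ge1/(2L)$ and
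\[
y\le y(0)=\frac{\pi}{4L}\sum_{n\in\Z}\sech\frac{\pi^2n}{2L}<\frac{1.03\,\pi}{4L}
<\frac{\sqrt3}{2L}.\qedhere
\]
\end{proof}

We call a lattice \emph{exceptional} if it is similar to $\Z+(\frac12+i\beta)\Z$ with
$\beta\ge\sqrt3/2$.

\begin{corollary}\label{cor:low}
\begin{enumerate}
\item A datum of genus one with a closing point has $t>\pi/4$. If the curvature of
$a(\del X)$ vanishes there, then $t>1$.
\item Let a datum with $g\le1$ and $t\le1$ have all three half periods as marks. Then
$\Lambda$ is exceptional and $t\ge\pi/(2\sqrt3)$. For $g=1$ the closing points lie at
$x=\pm\frac14$ and $\Lambda=\Z+2(x+iy)\Z$. For $g=0$ they give the vertices of a regular
hexagon, any two diameters of which generate $\Lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
At a closing point, $1$ and $2(x+iy)$ span a sublattice of $\Lambda$ of some index $l$.
Then $t=l\pi m/(2y)$, and (1) follows from the lemma. If $t\le1$, then $l=1$ and
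$2y=|J|$. Two closing points with different marks thus have the same height, and their
abscissae differ by $\frac12$ modulo $1$. So $x=\pm\frac14$, and the lemma gives (2) for
$g=1$.

For $g=0$ three diameters of the disk are lattice vectors. If two of them span a
sublattice of index $l$, then $t\ge l\pi/4$, so again $l=1$. Three vectors of equal
length which generate $\Lambda$ in pairs make $\Lambda$ hexagonal, and then
$t=\pi/(2\sqrt3)$.
\end{proof}

\subsection{Compactness}
We first rule out degeneration of the torus, and then describe the limits of the curves.

\begin{lemma}\label{lem:lattices}
Let $t_0<1$. The lattices of the data with $g=2$ and $t\le t_0$ lie, up to similarity, in
a compact set.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:marks} there are two half periods with $h(c)=1$. One of the two
multipliers is $-1$ on a shortest vector of $\Gamma$. A solution of \eqref{eq:Dirac} is a
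Dirac eigenspinor with eigenvalue $1$ for the metric $4e^{2u}|dz|^2$ of area $4\pi t$.
Ammann and Humbert \cite[Theorem 3.2]{AH} proved that, along degenerating tori with
spinors antiperiodic on the shortest loop, the conformal infimum of the squared
eigenvalue times the area tends to $4\pi$.
\end{proof}

\begin{lemma}\label{lem:compact}
Consider a sequence of data of genus $g\in\{1,2\}$ with $\Lambda_n\to\Lambda$ and
$t_n\le t_0<1$, in which the $a_n(q_j)$ are distinct half periods. For a subsequence the
following holds.
\begin{enumerate}
\item The $\alpha_j$ converge to distinct points of $\bar\D\setminus\{0\}$. The limits in
$\D$ carry a datum with lattice $\Lambda$ and $t=\lim t_n$, and $a_n\to a$ uniformly as
maps $\bar\D\to J/{\pm}$. The limits on $S^1$, which we call \emph{nodes}, are closing
points.
\item On $S^1$ the forms $da_n$ are uniformly bounded. Away from the nodes they converge
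to $\pm da$, with a change of sign at each node.
\item If $B_n(1)=0$ for all $n$ and $1$ is a node, then $a(\del X)$ has zero curvature
over $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The holomorphic maps $a_n\colon\D\to J_n/{\pm}\cong\CP^1$ omit at least the fraction
$1-t_0$ of the area, and hence three uniformly separated points. So they are
equicontinuous with respect to the hyperbolic metric. In particular, $0$ and the
$\alpha_j$ keep a hyperbolic distance $\delta>0$ from each other.

By \eqref{eq:area} the $B_n$ are bounded. Thus the $w_n$ are bounded over a small circle
$|\lambda|=r$. As $|w_n|$ is a subharmonic function of $\lambda$,
\begin{equation}\label{eq:wbound}
|w_n|\le C(1-|\lambda|)\qquad\text{for }r\le|\lambda|\le1 .
\end{equation}
Now $d\bar a_n=\delbar w_n$. The gradient estimate for harmonic functions bounds
$da_n/d\lambda$ for $|\lambda|\ge2r$ outside the hyperbolic $\delta/4$-disks about the
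$\alpha_j$. Applied in a uniformizing parameter at $q_j$, it bounds the oscillation of
$a_n$ on these disks by $C(1-|\alpha_j|)$. So the $a_n$ are equicontinuous on $\bar\D$,
and the limits of the $\alpha_j$ are distinct. The limit of $B_n$ vanishes at the nodes
because the area is finite. Cancelling these factors leaves a Floquet pair by
\eqref{eq:wbound}, and $m_n\to m$. This proves (1).

Near a node use a coordinate $\varphi=-i\log\lambda+\text{const}$ in which the two roots
of $A_n$ are $\pm i\epsilon$. On $S^1$ we have
$\sqrt{\varphi^2+\epsilon^2}\to|\varphi|$, which gives (2). In the situation of (3),
\[
da_n=\frac{(\varphi-\varphi_n)F_n(\varphi)\,d\varphi}{\sqrt{\varphi^2+\epsilon^2}},
\qquad\varphi_n\in\R,\qquad F_n\to F=\pm\frac{da}{d\varphi},
\]
and $F(0)\ne0$ since the limit has genus at most one. The period of $da_n$ around
$[-i\epsilon,i\epsilon]$ is zero, because $w_n$ vanishes at $q_j$ and on $\del X$. So the
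mean of $(i\epsilon\cos\vartheta-\varphi_n)F_n(i\epsilon\cos\vartheta)$ over $\vartheta$
is zero. Hence $-2\varphi_n/\epsilon^2\to F'(0)/F(0)$, and this number is real.
\end{proof}

\section{Deformations in spectral genus two}\label{sec:two}
Let $g=2$, so that $X$ is a torus with one hole. Let $k_1,k_2$ be the periods of $da$ on
a basis of $H_1(X)$. They are independent over $\R$. Otherwise we could scale them to be
real, and $a-b$ would be an odd meromorphic function of degree two on a curve of genus
two. Unless another lattice is named we take the \emph{period lattice} $\Z k_1+\Z k_2$,
with positively oriented basis. Then $t$ is a smooth function on the $4$-manifold
$\mathcal P$ of pairs $\{\alpha_1,\alpha_2\}$. A larger lattice multiplies $t$ by the
index.

\subsection{The variation of the energy}
In the scaling of (S2) we have $|B(0)/B^*(0)|=m>1$, since $m$ is the mean of $\cosh2u$.
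So the product of the two zeros of $B$ has modulus greater than one. Therefore $da$ and
$db$ have common zeros only if $B$ has a zero on $S^1$. This zero is then simple, and it
is the only common zero of $B$ and $B^*$. We call it a \emph{cusp}.

Define $\theta=(\theta_1,\theta_2)$ by
\[
a=k_1\theta_1+k_2\theta_2,\qquad b=\bar k_1\theta_1+\bar k_2\theta_2 .
\]
The $\theta_j$ are real on $\del X$ and have integer periods on $\Sigma$. Let a dot
denote the derivative along a tangent vector of $\mathcal P$, at fixed $\lambda$. Then
the $\dot\theta_j$ are odd meromorphic functions with at most simple poles at the branch
points. The even form $\dot\theta_1d\theta_2-\dot\theta_2d\theta_1$ is regular at $q_j$,
since it does not change if we differentiate at fixed $\sqrt{\lambda-\alpha_j}$ instead.
Counting poles at $0$ and $\infty$ we obtain
\begin{equation}\label{eq:Q}
\dot\theta_1d\theta_2-\dot\theta_2d\theta_1=Q\,\frac{d\lambda}{i\lambda},\qquad
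Q=\bar Q_1\lambda^{-1}+Q_0+Q_1\lambda,\quad Q_0\in\R .
\end{equation}
Now $t$ is the area of $a$ in the real coordinates given by $k_1,k_2$, and these
coordinates restrict to $\theta$ on $\del X$. Hence $\dot t$ is the integral of
\eqref{eq:Q} over $\del X$:
\begin{equation}\label{eq:tdot}
\dot t=4\pi Q_0 .
\end{equation}

If $Q=0$, then $\dot\theta=d\theta(v)$ for a meromorphic vector field $v$ on $\CP^1$. It
is tangent to $S^1$, vanishes at $0$ and $\infty$, has no pole except possibly at a cusp,
and satisfies $v(\alpha_j)=-\dot\alpha_j$. Without a cusp $v$ is an infinitesimal
rotation. A dimension count gives

\begin{lemma}\label{lem:Q}
At a point of $\mathcal P$ without cusp every $Q$ as in \eqref{eq:Q} occurs, and $Q$
determines the tangent vector up to an infinitesimal rotation.
\end{lemma}

\subsection{Cusps}
We write $\lambda=e^{i\varphi}$ and denote derivatives in $\varphi$ by primes. The
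argument $0$ stands for $\varphi=0$.

\begin{lemma}\label{lem:nocrit}
The set $\mathcal K=\{B(1)=0\}\subset\mathcal P$ is a smooth surface on which $t$ has no
critical point.
\end{lemma}
\begin{proof}
On $\mathcal K$ we have $\theta'(0)=0$ and $\theta''(0)\ne0$. Since
$Q=\det(\dot\theta,\theta')$, a tangent vector of $\mathcal P$ with
$\dot\theta(0)=\dot\theta'(0)=0$ has $Q=O(\varphi^3)$, and so $Q=0$. Its vector field $v$
is holomorphic with zeros at $0,1,\infty$, so the tangent vector is zero. Thus
$\theta(0)$ and $\theta'(0)$ are local coordinates on $\mathcal P$, and $\mathcal K$ is a
surface with coordinates $\theta(0)$. Because $Q_0=Q+Q''$, along $\mathcal K$ we have
\[
\dot t=4\pi\det(\dot\theta(0),\theta'''(0)).
\]
It remains to show that $\theta'''(0)\ne0$.

Substitute $\lambda=(\kappa-i)/(\kappa+i)$. The cusp moves to $\kappa=\infty$, where
$1/\kappa$ is an odd function of $\varphi$, and $p$ lies over $\kappa=i$. The curve
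becomes $\rho^2=(\kappa^2+1)R(\kappa)$ with a real polynomial
\[
R=\kappa^4-2r\kappa^3+R_2\kappa^2+R_1\kappa+R_0
\]
which is positive on $\R$. Up to a factor, $da=(1-\frac{c}{\kappa+i})\,d\kappa/\rho$ with
$c\in\C$. Suppose $\theta'''(0)=0$. Then $da/d\kappa$ has no term $\kappa^{-4}$ at
infinity, which means $c=r$. So
\[
da=\Big(1-\frac r{\kappa+i}\Big)\frac{d\kappa}\rho,\qquad
db=\Big(1-\frac r{\kappa-i}\Big)\frac{d\kappa}\rho,\qquad m=\frac{r(r-2i)}{R(i)},
\]
the last formula by expansion at $p$. As $m>0$, we have $r\ne0$ and
\begin{equation}\label{eq:Ri}
1-R_2+R_0=r^2/m,\qquad 2r+R_1=-2r/m .
\end{equation}
Put $\omega=(\kappa-r)(\kappa^2+1)\,d\kappa/\rho$. Differentiating and using
\eqref{eq:Ri} we find
\[
\omega-d\Big(\frac{\rho}{\kappa^2+1}\Big)
=-\frac rm\,\frac{\kappa^2-r\kappa-1}{\kappa^2+1}\,\frac{d\kappa}{\rho}
=\mu\,da+\bar\mu\,db,\qquad\mu=-\frac{r+2i}{2m}.
\]
Therefore $\Im\omega$ is the differential of the odd function
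$\Im\big(\rho/(\kappa^2+1)-\bar\mu w\big)$. This function vanishes over $\R$. Since
$\omega$ is regular at $p$, it also vanishes at $p$. Integration along $\kappa=is$ gives
\begin{equation}\label{eq:segment}
\int_0^1\Re\frac{r-is}{\sqrt{R(is)}}\;\sqrt{1-s^2}\,ds=0,
\end{equation}
with the root continued from $\sqrt{R(0)}>0$. But by \eqref{eq:Ri}
\[
\Im R(is)=-2rs\,(1-s^2+1/m).
\]
If $r>0$, both $\sqrt{R(is)}$ and $r-is$ lie in the open fourth quadrant for $0<s<1$. If
$r<0$, both $\sqrt{R(is)}$ and $-(r-is)$ lie in the open first quadrant. In either case
the integrand of \eqref{eq:segment} has a strict sign, a contradiction.
\end{proof}

\begin{theorem}\label{thm:cusp}
A datum of genus two with a cusp has $t>1$.
\end{theorem}
\begin{proof}
Otherwise $\inf_{\mathcal K}t<1$ by Lemma~\ref{lem:nocrit}. Theorem~\ref{thm:marks} and
Lemma~\ref{lem:lattices} allow us to apply Lemma~\ref{lem:compact} to a minimizing
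sequence. The infimum is not attained, so the limit has genus at most one. Its boundary
curve is immersed, and hence $1$ must be a node. The limit then has $t<1$ and a closing
point of zero curvature. This is impossible for a circle, and
Corollary~\ref{cor:low} excludes it in genus one.
\end{proof}

\subsection{The closing condition}
After a rotation we may assume that a given closing point is $\lambda=1$. The two points
over $1$ cut $\del X$ into two arcs. Let $D$ be the integral of $da$ over one of them.
Since $a$ is odd, $1$ is a closing point if and only if $D\in\Lambda$. We put
\[
\mathcal C=\{D=0\}\subset\mathcal P .
\]

\begin{theorem}\label{thm:closing}
Let a datum of genus two, with any lattice $\Lambda$, have $t\le1$ and closing point $1$.
Then $\Lambda$ is the period lattice, $D=0$ and $t>\pi/(2\sqrt3)$.
\end{theorem}
\begin{proof}
There is no cusp by Theorem~\ref{thm:cusp}. Rotations move $\theta(0)$ in the direction
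$\theta'(0)$, and the value of $Q$ at $\lambda=1$ measures its transversal motion. So
$\theta(0)\colon\mathcal P\to\R^2$ is a submersion by Lemma~\ref{lem:Q}. Choosing
$Q=\cos\varphi-1$ we can lower $t$ within a level set. Let $\Lambda$ follow the periods
$k_1,k_2$ linearly. Then $1$ stays a closing point, and neither the index of the period
lattice nor the lattice coordinates of $D$ change.

Suppose that there are data as in the theorem with index greater than one or with
$D\ne0$. The infimum of $t$ over them is less than $1$ and is not attained. A minimizing
sequence therefore acquires nodes, and its limit is as in Corollary~\ref{cor:low}(2). The
periods $2\int_p^{q_j}da_n$ converge to a basis of the limit lattice, so the index is one
for large $n$. By Lemma~\ref{lem:compact}(2), $D_n$ converges to the alternating sum of
the chords between consecutive closing points. In genus one this is $\frac12-\frac12$. In
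genus zero it is the alternating sum of three consecutive sides of a regular hexagon.
Both are zero, and $D_n\in\Lambda_n$ gives $D_n=0$ for large $n$, a contradiction.

In the same way, the infimum of $t$ over all data as in the theorem is not attained. By
Corollary~\ref{cor:low}(2) it is at least $\pi/(2\sqrt3)$.
\end{proof}

The equation $D=0$ can be solved geometrically.

\begin{lemma}\label{lem:tripod}
The set $\mathcal C$ is a continuous image of $(0,\infty)^2$, and hence connected.
\end{lemma}
\begin{proof}
Let $\chi$ be the bounded harmonic function on $X$ with values $1$ and $-1$ on the two
arcs. It is odd. By Stokes' Theorem
\[
2\bar D=\int_{\del X}\chi\,d\bar a=\int_X\del\chi\wedge\delbar w=-\int_Xd(w\,\del\chi),
\]
which is a non-zero multiple of the value of $\del\chi$ at $p$. So $D=0$ if and only if
$p$ is a critical point of $\chi$.

Assume this. The odd form $\del\chi$ extends to $\Sigma$ with two simple poles, so it has
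four zeros. They are double zeros over $0$ and $\infty$. The zero set of $\chi$ thus
projects to a graph in $\bar\D$ with three edges at $0$, one edge at each of $\alpha_1$,
$\alpha_2$ and $1$, and no other vertex. By the maximum principle it has no cycle. So it
consists of three arcs from $0$ to $\alpha_1$, $\alpha_2$ and $1$. The complement in $\D$
is simply connected, and there $|\chi|$ is the imaginary part of a conformal map onto the
strip $\R\times(0,1)$. The two sides of each arc are identified isometrically.

Consequently the disk with its four marked points is obtained from the strip as follows.
For some $\ell_1,\ell_2>0$, fold each of the intervals $[-2\ell_1,0]$ and $[0,2\ell_2]$
of the lower edge at its midpoint, and glue the two remaining rays to each other.
Conversely, any $\ell_1,\ell_2$ give a disk with four marked points. The height in the
strip lifts to the function $\chi$ on the double cover, and the cone angle $3\pi$ at $0$
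makes $p$ a critical point. Nearby parameters give disks related by piecewise affine maps
of small dilatation, so the $\alpha_j$ depend continuously on them.
\end{proof}

\section{The Hele-Shaw flow on a torus}\label{sec:HS}
It remains to find the lattices and energies which occur on $\mathcal C$. We normalize
$|J|=1$ and let $G$ be the Green function, $\Delta G=1-\delta_0$.

\subsection{The topology of the fluid domain}
For $0<t<1$ the obstacle problem
\[
V_t\ge0,\qquad\Delta V_t=\mathbf 1_{\Omega_t}-t\,\delta_0,\qquad\Omega_t=\{V_t>0\}
\]
has a unique solution on $J$, see \cite{GR}. We use its standard properties. It is even,
of class $C^{1,1}$ away from $0$, non-decreasing in $t$, and continuous in $t$ and
$\Lambda$. The set $\Omega_t$ is connected and has area $t$. On a disk of radius $r$
centered in $\Omega_t$ we have $\sup V_t\ge r^2/4$. Since $\min V_t=0$ and
$\Delta(V_t-tG)\to0$ in $L^2$, the function $V_t$ increases to $G-\min G$ as $t\to1$.

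For $t'>t$ the difference $V_{t'}-V_t$ is at least $t'-t$ times the Dirichlet Green
function of $\Omega_t$. So it is at least a positive constant times $t'-t$ on each
compact subset of $\Omega_t$. Under this hypothesis Figalli, Ros-Oton and Serra
\cite[Theorem 1.1]{FRS} show that, in dimension at most four, the free boundary has no
singular point for almost every $t$. We call such times \emph{regular}. At a regular time
$\del\Omega_t$ consists of finitely many disjoint analytic Jordan curves \cite{KN}.

\begin{lemma}\label{lem:topology}
At a regular time $\Omega_t/{\pm}$ is a disk.
\end{lemma}
\begin{proof}
Write $\Omega$ and $V$ for $\Omega_t$ and $V_t$. If $\Omega$ is planar, it lifts to a
cylinder covering $J$. The lift of $V$, extended by zero, is the unique compactly
supported solution of the obstacle problem there. Hence it is even in the axial
coordinate $y$, and the maximum principle gives $\del_yV\le0$ for $y>0$. So $\Omega$ lies
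between two symmetric graphs. It is a disk or an annulus, and its quotient is a disk.

Otherwise $\Omega$ has genus one, and its complement consists of $n\geq1$ closed disks,
the \emph{holes}. The Schwarz reflection
\[
S\colon\bar\Omega\setminus\{0\}\to J,\qquad S(k)=k-4V_{\bar k}(k),
\]
is antiholomorphic and fixes $\del\Omega$ pointwise. The form $d\bar S$ on $\Omega$ and
the form $d\bar k$ on its mirror image make up a meromorphic differential on the double,
which has genus $n+1$. Its only pole is a double pole at $0$. So $S$ has $2n+2$ critical
points, counted with multiplicity, all in $\Omega\setminus\{0\}$.

We claim that each hole $H$ is reached by the orbits of at least three critical points.
Near $0$ the map $S$ is a homeomorphism onto a neighborhood of $\infty$ in $\C$, followed
by the projection to $J$. Hence a local inverse of $S$ can be continued along any path
until it meets a critical point or $\del\Omega$, and no component of $S^{-1}(H)$
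accumulates at $0$. Let $Z_1$ be the component of $S^{-1}(\operatorname{int}H)$ which
contains a collar of $C_0=\del H$. It is mapped properly onto $\operatorname{int}H$, with
some degree $d$. The collar is one end of $Z_1$. There is another, since otherwise
$Z_1\cup H$ would be all of $J$. So $d\ge2$, and $Z_1$ has Euler characteristic $e\le0$.
It contains $d-e\ge2$ critical points.

Suppose that no third critical point reaches $H$. Then $d=2$, and $Z_1$ is an annulus
whose second boundary curve $C_1\subset\Omega$ is mapped homeomorphically onto $C_0$. The
inverse of $S$ near $C_1$ continues to a single valued branch on $\bar Z_1$. Its image is
a closed annulus $\bar Z_2$ attached to $Z_1$ along $C_1$. Repeating this we obtain a
chain of annuli $Z_j\subset S^{-j}(\operatorname{int}H)$ of equal modulus. They are
disjoint, because their points leave $\Omega$ after different numbers of steps. Their
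essential loops wind around $H$ and so have length bounded below. The areas of the $Z_j$
are then bounded below too, which is absurd. This proves the claim.

We conclude that $3n\le2n+2$. If $n=2$, each hole is reached by exactly three critical
points. But $S$ is odd, so the number of critical points reaching a hole with $H=-H$ is
even. Thus either there is one hole, or there are two which are exchanged by
$k\mapsto-k$. In both cases $\Omega/{\pm}$ is the sphere $J/{\pm}$ with one disk removed.
\end{proof}

\subsection{Embedded spectral data}
\begin{definition}
A spectral datum is \emph{embedded} if $a\colon X\to J$ is injective and $U\ge0$. A
lattice, or a torus, is \emph{admissible} if it is not exceptional and $G$ does not
attain its minimum at a half period.
\end{definition}

By Lin and Wang \cite{LW1,LW2} the condition on $G$ holds if and only if $G$ has five
critical points. Admissibility is an open condition. By Hurwitz's theorem, limits of
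embedded data are embedded.

At a regular time $\Omega_t$ is an embedded datum. Indeed, take for $\lambda$ a Riemann
map of $\Omega_t/{\pm}$ centered at $0$, for $a$ the inclusion, and put
$w=4\,\del_kV_t$. The genus is the number of half periods in $\Omega_t$. We define the
\emph{last arrival time}
\[
t_*(\Lambda)=\sup\{t<1\,;\,V_t\text{ vanishes at some half period}\}.
\]
It is upper semicontinuous in $\Lambda$, and $t_*<1$ if and only if $G$ does not attain
its minimum at a half period.

\begin{lemma}\label{lem:embedded}
A lattice is the period lattice of an embedded element of $\mathcal C$ if and only if it
is admissible. This element is unique, $a$ is unique up to sign, and $t=t_*$.
\end{lemma}
\begin{proof}
Take an embedded element of $\mathcal C$. It has $t\le1$, so it has no cusp, and its
marks are the three half periods. The closed analytic curve $a(\del X)$ is immersed. It
is disjoint from $a(X)$ and is not multiply covered, because $a$ is injective. Hence it
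has finitely many double points, and near any other point $a(X)$ lies on one side of it.
It follows that $t<1$ and that $a(X)$ is the interior of its closure. By \eqref{eq:U} the
function $U\circ a^{-1}$, extended by zero, is $V_t$. So $a(X)$ is the interior of
$\bar\Omega_t$.

For $t'>t$ the difference $V_{t'}-V_t$ is positive and harmonic on $a(X)\setminus\{0\}$.
At a zero of $V_{t'}$ both gradients vanish, so Hopf's lemma gives
\begin{equation}\label{eq:Hopf}
a(\bar X)\subset\Omega_{t'} .
\end{equation}
As $V_t$ vanishes at the mark of the closing point, $t=t_*$. Thus the lattice determines
$a(X)$. This domain determines $\lambda$ up to a rotation, which is fixed by the closing
point. Uniqueness follows.

Suppose that $\Lambda$ is exceptional. Then $J$ has a reflection which fixes the half
period $c$ of a shortest lattice vector and exchanges the other two. The domain $a(X)$ is
invariant and contains exactly two half periods, so it omits $c$. On the other hand, the
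flow consists of round disks until it reaches $c$. Since $a(X)$ is not a disk, the proof
of \eqref{eq:Hopf} gives $c\in\Omega_t$. This contradiction shows that $\Lambda$ is
admissible.

Conversely, let $\Lambda$ be admissible, and let regular times increase to $t_*<1$. The
corresponding data have genus at most two. By Lemma~\ref{lem:compact}, or trivially in
genus zero, a subsequence converges to an embedded datum with $t=t_*$ and
$a(\bar X)\supset\bar\Omega_{t_*}$. The bound $\sup V_t\ge r^2/4$ for $t>t_*$ shows that
$\bar\Omega_{t_*}$ contains all half periods. A half period in $a(X)$ is one of the
$a(q_j)$, since $a$ is odd and injective. So all three are marks. By
Corollary~\ref{cor:low}(2) the genus is two. By Theorem~\ref{thm:closing} the limit lies
in $\mathcal C$ after a rotation, and its period lattice is $\Lambda$.
\end{proof}

For the hexagonal lattice the round disk reaches all half periods at once, so that
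$t_*=\pi/(2\sqrt3)$. All nearby lattices which are not exceptional are therefore
admissible.

\begin{theorem}\label{thm:embedded}
Every element of $\mathcal C$ is embedded.
\end{theorem}
\begin{proof}
The embedded elements form a non-empty closed subset. By Lemma~\ref{lem:tripod} it
suffices to show that it is open. Let $\alpha\in\mathcal C$ be embedded. It has no cusp,
so near $\alpha$ the set $\mathcal C$ is a level surface of $\theta(0)$.

We claim that $\tau=k_2/k_1$ is a local coordinate on this surface. If $\dot\tau=0$, we
can scale $B$ so that $\dot k_1=\dot k_2=0$. Then \eqref{eq:Q} is a multiple of
$\dot a\,db-\dot b\,da$, which has at most a simple pole at $p$. So $Q$ is constant. From
$\dot\theta(0)=0$ we get $Q=0$. By Lemma~\ref{lem:Q} the tangent vector is a rotation,
and it vanishes because $\dot\theta(0)=0$ and $\theta'(0)\ne0$.

Now let $\alpha^n\to\alpha$ in $\mathcal C$, with period lattices $\Lambda_n\to\Lambda$.
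For large $n$ these are admissible, with $t_*(\Lambda_n)\le t_0<1$. Let
$\tilde\alpha^n$ be the embedded element with lattice $\Lambda_n$. A limit of these, in
the sense of Lemma~\ref{lem:compact}, is embedded and has all half periods as marks. It
has genus two since $\Lambda$ is not exceptional. By Lemma~\ref{lem:embedded} it equals
$\alpha$. The periods $k_j$ of $\alpha^n$ and $\tilde\alpha^n$ lie in $\Lambda_n$ and, after
a choice of sign, have the same limits. So they agree for large $n$, and the claim gives
$\alpha^n=\tilde\alpha^n$.
\end{proof}

\section{Classification and energy estimates}\label{sec:final}
We return to harmonic maps. A non-constant conformal one is holomorphic or
antiholomorphic of some degree $d\ge2$, with energy $4\pi d$. A non-conformal one with
$E\le8\pi$ has a smooth spectral curve of genus at most two by Theorem~\ref{thm:marks}.
By (S3) the datum and the closing point determine it up to translations and rotations.
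Genus one is described by \eqref{eq:genus1} and the proof of Corollary~\ref{cor:low}.
Genus two is described by Theorem~\ref{thm:closing}, Lemma~\ref{lem:embedded} and
Theorem~\ref{thm:embedded}. Since $J$ is similar to $T$, we have proved the following.

\begin{theorem}\label{thm:main}
Let $N\colon T\to S^2$ be a non-constant harmonic torus with $E(N)\le8\pi$. Up to
translations of $T$ and rotations of $S^2$, exactly one of the following holds.
\begin{enumerate}
\item $N$ is an elliptic function of degree two or the conjugate of one, and $E(N)=8\pi$.
\item $N$ is a homomorphism onto a great circle.
\item $N$ has spectral genus one and is determined by numbers $L>0$ and $s$ with
$\pi m\le2y(s)$, in the notation of \eqref{eq:genus1}. The torus has modulus
$2(x(s)+iy(s))$, and
\[
E(N)=\frac{4\pi^2m}{y(s)}>2\pi^2 .
\]
All such $L$ and $s$ occur.
\item $N$ has spectral genus two, $T$ is admissible, and
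\[
\frac{4\pi^2}{\sqrt3}<E(N)=8\pi\,t_*(\Lambda)<8\pi .
\]
Every admissible torus carries exactly one such map.
\end{enumerate}
\end{theorem}

For $s=0$ and $L\to\infty$ the energy in (3) tends to $2\pi^2$. These maps are the
normals of unduloids approaching the cylinder. The energy in (4) tends to $4\pi^2/\sqrt3$
as $T$ approaches the hexagonal torus, by the semicontinuity of $t_*$. By (S1), a
non-conformal map has $g\le1$ exactly if it is equivariant under a one-parameter group of
translations. We obtain the conjecture of \cite{FLPP} together with the next two
thresholds.

\begin{corollary}
Let $N\colon T\to S^2$ be a harmonic torus.
\begin{enumerate}
\item If $E(N)\le2\pi^2$, then $N$ is a homomorphism into a great circle.
\item If $E(N)\le4\pi^2/\sqrt3$, then $N$ is equivariant.
\item If $N$ is not conformal and has spectral genus at least three, then $E(N)>8\pi$.
\end{enumerate}
The constants in (1) and (2) are optimal.
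\end{corollary}

We do not claim that the constant in (3) is optimal. Finally, Theorem~\ref{thm:cusp} has
a consequence at all energies. A torus of constant mean curvature one in $\R^3$ has
induced metric $4e^{2u}|dz|^2$, area $4\pi t$ and $g\ge2$. Its translational periods
vanish, which means that $da$ vanishes over the closing point \cite{Bo}.

\begin{corollary}
Let $f\colon T\to\R^3$ be a torus of constant mean curvature one and spectral genus
$g\ne3$. If its metric is invariant under a group of $n$ translations of $T$, then
$\operatorname{area}(f)>4\pi n$.
\end{corollary}
\begin{proof}
Otherwise $u$ descends to a torus on which $t\le1$. By Theorem~\ref{thm:marks} its curve
is smooth of genus at most three, and hence of genus two. It has a cusp, which
contradicts Theorem~\ref{thm:cusp}.
\end{proof}

\end{document}
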